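\documentclass[10pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newenvironment{restated}[1]{\par\medskip\noindent\textbf{Theorem~\ref{#1}.}\itshape}{\par\medskip}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\bCP}{\overline{\mathbb{CP}^2}}
\newcommand{\SSr}{\#^r(S^1\times S^2)}
\newcommand{\HH}{\mathit{HH}}
\newcommand{\BN}{\mathrm{BN}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
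\newcommand{\hP}{\widehat{\mathbf{P}}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}

\begin{document}

\title[Adjunction for Rasmussen's invariant in doubles]{Adjunction for Rasmussen's invariant in doubles,\\ with applications to homotopy four-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Rasmussen's invariant over a field $\F$ satisfies the adjunction inequality in the connected sum of $\#^t\bCP$ with the double of any four-dimensional $2$-handlebody $Z$ such that $H_2(Z;\F)=0$. The main step is to compute the invariant for balanced cables of homologically independent links in $\SSr$, using Hochschild classes of arc algebras that come from the Batson--Seed deformation. As applications, we show that the invariant vanishes on knots that are slice in a geometrically simply connected homotopy $4$-sphere, or in a homotopy $4$-sphere built from a balanced presentation of the trivial group. It also vanishes on every knot that has the same zero-surgery as a ribbon knot.
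\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Ras}, Rasmussen used Lee's deformation \cite{Lee} of Khovanov homology to define a knot invariant $s$, and proved that $|s(K)|/2$ bounds from below the genus of any smooth surface in $B^4$ with boundary $K$. Beliakova and Wehrli \cite{BW} extended this to links. The proof relies on movies of link diagrams, so it does not apply in other four-manifolds. Freedman, Gompf, Morrison and Walker \cite{FGMW} therefore suggested looking for a knot with $s\neq0$ that is slice in a homotopy ball. Such a search cannot succeed with the invariant $\tau$ from knot Floer homology, which satisfies an adjunction inequality in all negative definite four-manifolds \cite{OS}.

Manolescu, Marengon, Sarkar and Willis asked whether $s$ obeys the same inequality, and in particular whether it does so in homotopy balls \cite[Questions 9.7 and 9.11]{MMSW}. They proved it for null-homologous surfaces in $\#^t\bCP$, and Ren \cite{Ren} proved it there for all homology classes. Ren and Willis \cite{RW} then placed these results in the framework of skein lasagna modules. To apply them to a homotopy sphere, one must know that it is a connected summand of some $\#^t\bCP$. This holds for Gluck twists on $S^4$. For the spheres coming from balanced presentations of the trivial group, it is the subject of \cite[Question 9.12]{MMSW}. (Exotic homotopy spheres, detected by skein lasagna modules, have recently been announced. We know this work only through the account in \cite{AP}, and nothing below depends on it.)

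In this paper we prove the inequality under a hypothesis on handle decompositions, without having to recognize the manifold or its blow-ups. Fix a field $\F$ of any characteristic, and let $s$ be Rasmussen's invariant over $\F$. A \emph{$2$-handlebody} is a compact, connected, oriented, smooth four-manifold $Z$ built from handles of index at most two. Its double is $DZ=\partial(Z\times I)$.

\begin{theorem}\label{thm:main}
Let $Z$ be a $2$-handlebody with $H_2(Z;\F)=0$, and let $X=DZ\,\#\,(\#^t\bCP)$ with $t\geq0$. Let $\Sigma\subset X\setminus(B^4\sqcup B^4)$ be an oriented cobordism from $L_1\subset S^3$ to $L_2\subset S^3$, each of whose components meets $L_2$. Then
\[
s(L_2)\leq s(L_1)-\chi(\Sigma)-[\Sigma]^2-|[\Sigma]|.
\]
\end{theorem}

Here $[\Sigma]^2=-\sum d_j^2$ and $|[\Sigma]|=\sum|d_j|$, where the $d_j$ are the intersection numbers of $\Sigma$ with the $t$ exceptional spheres. We allow $L_1=\varnothing$, with $s(\varnothing)=1$. The case $Z=B^4$ is Ren's inequality. In general, $\pi_1(X)\cong\pi_1(Z)$ need not be trivial or even finite.

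\begin{corollary}\label{cor:spheres}
Let $X$ be obtained, by connected sums and Gluck twists, from manifolds of the following kinds:
\begin{enumerate}[label=(\alph*)]
\item $\F$-homology $4$-spheres that have a handle decomposition without $1$-handles, or one without $3$-handles;
\item doubles of $\F$-acyclic $2$-handlebodies.
\end{enumerate}
If $L$ bounds an oriented surface $\Sigma\subset X\setminus B^4$ with no closed components, then $s(L)\leq1-\chi(\Sigma)$. Links that are concordant in $X\setminus(B^4\sqcup B^4)$ have the same $s$-invariant. In particular, if $L$ bounds disjoint disks in $X\setminus B^4$, then $s(L)=1-|L|$.
\end{corollary}

Class (a) contains all geometrically simply connected homotopy spheres. Class (b) contains the spheres associated to all balanced presentations of the trivial group, whether or not they are Andrews--Curtis trivial. Thus the strategy of \cite{FGMW} cannot work for either family.

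Another source of homotopy spheres was studied by Manolescu and Piccirillo \cite{MP}. If $K$ is slice and $K'$ has the same zero-surgery, then $K'$ is slice in a homotopy ball, and one hopes to find such a pair with $s(K')\neq0$. Nakamura \cite{Nak} ruled this out for a family of zero-surgery homeomorphisms that includes the examples of \cite{MP}. A much larger computer search is described in \cite{DG}. When $K$ is ribbon, we can rule it out for all homeomorphisms.

\begin{corollary}\label{cor:zero}
Let $L$ be an $m$-component ribbon link, and let $L'$ be an $m$-component link whose zero-surgery is diffeomorphic to that of $L$. Then $s(L')=1-m$, and each component of $L'$ has $s=0$.
\end{corollary}

Taking $L$ to be the unlink, we see that $s$ cannot detect a counterexample to the generalized Property R conjecture \cite{GST} by obstructing sliceness.

It is not known whether $s$ vanishes on all rationally slice knots. Levine \cite{Levine} observed that the examples known to him were all slice in connected sums of a single rational homology sphere $X_0$, an $S^2$-bundle over $\mathbb{RP}^2$.

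\begin{corollary}\label{cor:rational}
Suppose $\operatorname{char}\F\neq2$. Then $s$ vanishes on every knot that is slice in a connected sum of copies of $X_0$. If $K$ is strongly negative amphichiral, $U$ is the unknot and $Q$ is any pattern, then $s(Q(K))=s(Q(U))$.
\end{corollary}

Some strongly negative amphichiral knots bound no null-homologous disk in any $\#^t\CP$ \cite{Brod}, so the earlier inequalities do not apply to them in the same way.

We derive Theorem~\ref{thm:main} from a calculation of the $s$-invariant for links in $\SSr$ defined in \cite{MMSW}. Given a framed link $J=J_1\cup\dots\cup J_m$, let $J(\vec n)$ be obtained by replacing each $J_i$ with $2n_i$ parallel copies, $n_i$ in each direction.

\begin{theorem}\label{thm:cable}
Let $J\subset\SSr$ be a framed link whose components are linearly independent in $H_1(\SSr;\F)$. Let $L_0$ be a link disjoint from a neighborhood of $J$, and contained in some ball in $\SSr$ (which may meet $J$). Then
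\[
s(L_0\cup J(\vec n))=s(L_0)-2(n_1+\dots+n_m).
\]
\end{theorem}

The answer does not depend on the framings, on the knotting of $J$, or on its linking with $L_0$. The case $J=S^1\times\{\mathrm{pt}\}$, $L_0=\varnothing$ is \cite[Theorem 1.6]{MMSW}. In characteristic two, which is not treated there, the left-hand side means the stable value of $s(D(k))$ for a diagram $D$ as in Section~\ref{sec:setup}.

The homology classes of the $J_i$ enter the proof through the following result about Khovanov's arc algebra $A_N$ on $N$ points. There is a restriction map $\res\colon\HH^*(A_{N+N'})\to\HH^*(A_N\otimes A_{N'})$, which we recall in Section~\ref{sec:notation}.

\begin{theorem}\label{thm:g}
Work over $\F$, and let $u,z$ be variables with $u^2=0$. For each even $N$ there is an element
\[
g_N=1+\sum_{j=1}^{N/2}(a_j+b_ju)z^j,\qquad a_j,b_j\in\HH^{2j}(A_N),
\]
such that:
\begin{enumerate}[label=(\roman*)]
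\item $\res(g_{N+N'})=g_N\otimes g_{N'}$;
\item a bounded complex of finitely generated $A_N$-modules is perfect if and only if all the $a_j$ and $b_j$ act nilpotently on it.
\end{enumerate}
\end{theorem}

The idea is that each cable carries a class $\gamma_i$ of this kind, and each $1$-handle imposes a relation $\prod_i\gamma_i^{m_{ji}}=1$, where $m_{ji}$ is the algebraic number of times $J_i$ runs over it. Independence forces $\gamma_i=1$. By (ii), this lets us insert Rozansky's projector into each cable without changing $s$, after which the link can be untangled.

Several ingredients come from earlier work. The reduction of adjunction inequalities to cables is from \cite[Section 6]{MMSW}, and was developed in \cite{Ren,RW}. Splitting a map by doubling is the method used for ribbon cobordisms in \cite{Zemke,DLVW}. Our use of the dual projector was suggested by Sullivan and Zhang's description \cite{SZ} of a $2$-handle attached along a meridian. The class $g_N$ is built from the Batson--Seed deformation \cite{BS} and its crossing change maps; compare \cite{GH}. Classes in degrees $2,4,\dots,N$ appear in Rozansky's conjectural description of $\HH^*(A_N)$ \cite{Roz}. The arguments with Koszul objects and Tate homology are standard in the theory of support varieties \cite{Buch,EHSST,BIK}.

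We do not settle the questions of \cite{MMSW} in full. Arbitrary homotopy spheres, and arbitrary negative definite manifolds, remain out of reach.

\medskip
\noindent{\bf Organization of the paper.} Section~\ref{sec:arc} sets up modules over arc algebras and the finite approximation of projectors. In Section~\ref{sec:g} we construct $g_N$ and prove Theorem~\ref{thm:g}. We use it in Section~\ref{sec:cables} to prove Theorem~\ref{thm:cable}. Theorem~\ref{thm:main} and its corollaries are proved in Section~\ref{sec:adj}, and Section~\ref{sec:open} describes what remains open.

\section{Arc algebras and diagrams with holes}\label{sec:arc}

\subsection{Notation and conventions}\label{sec:notation}
\begin{itemize}[leftmargin=*]
\item Let $R=\F[h]$. We use Bar-Natan's category of flat tangles and dotted cobordisms \cite{BN} for the Frobenius algebra $V=R[u]/(u^2-hu)$. Both $h$ and a dot have quantum degree $-2$. A tube between two sheets equals $x+x'-h$, where $x,x'$ are the dots on the sheets. Sliding a dot $x$ through a crossing turns it into $h-x$, up to homotopy. Differentials raise the homological degree. When we set $h=0$, we keep the same notation.

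\item For $L\subset S^3$, the homology $\BN(L)$ is a bigraded $R$-module. The quotient $\BN(L)/(h-1)$ is filtered by the images of the homogeneous parts, and has a basis $[\mathfrak s_o]$ indexed by orientations. Choose a basepoint on each component. For the given orientation $o$, we call the span of $[\mathfrak s_o]$ the \emph{Lee line}. It lies in homological degree zero and is a joint eigenspace of the dots at the basepoints. Each eigenvalue is $0$ or $1$, according to the checkerboard color to the left of $o$ at that basepoint. By definition, $s(L)-1$ is the filtration level of the Lee line. If $\operatorname{char}\F\neq2$, this agrees with the definition through Lee homology \cite{MTV}.

\item We use three facts, valid over any field; see \cite{BW,Ren}. If $\Sigma\subset I\times S^3$ is an oriented cobordism from $L$ to $L'$ and each of its components meets $L$, then
\begin{equation}\label{eq:cob}
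s(L)\leq s(L')-\chi(\Sigma).
\end{equation}
For split unions,
\begin{equation}\label{eq:split}
s(L\sqcup L')=s(L)+s(L')-1.
\end{equation}
Finally, let $T_{p,q}^k$ be the closure of $k\geq1$ positive full twists on $p+q$ strands, with $p$ oriented one way and $q$ the other. By \cite[Theorem 1.1]{Ren},
\begin{equation}\label{eq:torus}
s(T^k_{p,q})=(|p-q|-1)(k|p-q|-1)-2\min(p,q).
\end{equation}

\item For $N$ even, the arc algebra $A_N$ is the algebra of dotted cobordisms between crossingless matchings of $N$ points on the boundary of a disk \cite{Kh}. It is graded in non-positive degrees. For $h=0$ it is finite-dimensional and self-injective, and its simple modules are one-dimensional.

\item A \emph{holed diagram} $D$ is a tangle diagram in the complement of finitely many disks (\emph{holes}) in $S^2$. Each hole has an even number of endpoints and a marked point on its boundary. This identifies it with the standard disk, preserving orientation. Filling the holes with matchings in all ways gives a bounded complex $M(D)$, with a left action of an arc algebra at each hole. Its terms are projective over any one of these algebras.

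Reflecting matchings and reversing cobordisms defines an anti-automorphism $\iota$ of $A_N$, by which any of these actions can be viewed as a right action. Gluing two diagrams along a pair of holes then corresponds to the tensor product \cite{Kh}. A tangle in a rectangle is viewed as a diagram with holes above and below it, marked at their far ends. For the identity tangle $1_N$ we get the bimodule $M(1_N)=A_N$.

\item A flat $(N,N)$-tangle is \emph{split} if it has no through strands. The split tangles without circles give the indecomposable projective bimodules. Morphisms from a split tangle to any flat tangle are the same as maps of the associated bimodules.

\item We write $A^e=A\otimes A^{\mathrm{op}}$ and $\HH^*(A)=\Ext^*_{A^e}(A,A)$. A Hochschild class acts, by derived tensor product, on any complex with a left or right action of $A$. We only use classes of even degree. They form a commutative ring $\HH^{\mathrm{ev}}(A)$, whose action commutes with all morphisms in the derived category. Hence the objects on which a given class is nilpotent form a triangulated subcategory. A complex is \emph{perfect} if it is quasi-isomorphic to a bounded complex of finitely generated projective modules.

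\item Let $e\in A_{N+N'}$ be the sum of the idempotents of the matchings that join none of the first $N$ points to any of the last $N'$. Then $eA_{N+N'}e=A_N\otimes A_{N'}$, and passing from $M(D)$ to $eM(D)$ amounts to dividing a hole in two. Restriction of Hochschild cochains defines the ring map $\res$. The action of a class $c$ on $M$ induces the action of $\res(c)$ on $eM$. We use the same notation for a division into several parts.
\end{itemize}

\subsection{Moving an arc across a hole}
We call a set of parallel strands \emph{balanced} if half of them are oriented in each direction.

\begin{lemma}\label{lem:sweep}
There are graded involutions $\theta^+,\theta^-$ of the algebra $A_N$ with the following property. Suppose an arc of $D$ passes over (respectively, under) the $N$ strands leaving a hole $\alpha$, next to that hole. Let $D'$ be obtained by moving the arc across $\alpha$, which removes these crossings. Then, in the derived category of modules over all the holes, $M(D)$ is isomorphic up to shift to $M(D')$ with the action at $\alpha$ twisted by $\theta^+$ (respectively, $\theta^-$). The isomorphism commutes with dots placed away from the move. If the strands at $\alpha$ are balanced, there is no shift.
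\end{lemma}

\begin{proof}
Let $D_0$ be the part of $D$ in a disk containing $\alpha$ and the $N$ crossings. It has a second hole, with $N+2$ endpoints. Define $D'_0$ in the same way. For each matching placed in $\alpha$, there are $N/2$ Reidemeister II moves taking $D_0$ to $D_0'$. Thus $M(D_0)$ has homology in a single degree, and this homology is identified with $M(D_0')$ as an $A_{N+2}$-module. In the balanced case, half of the $N$ crossings are positive, so the identification preserves the bigrading.

The algebra $A_N$ is generated by undotted cobordisms $\gamma$ and by the dots $x$ at the endpoints. Performing $\gamma$ before or after the Reidemeister moves gives isotopic tangle cobordisms. By functoriality up to sign \cite[Section 8]{BN}, the element $\gamma$ acts on the homology as $\pm\gamma$ acts on $M(D_0')$. A dot $x$ acts as $h-x$, because it slides through one crossing on its way to the outer hole. Since $A_N$ acts faithfully on $M(D'_0)$, these rules define an endomorphism $\theta^\pm$ of $A_N$. Its square fixes the generators.

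Finally, $M(D)$ is the tensor product of $M(D_0)$ with the complex of the rest of $D$. The latter is a bounded complex of projective $A_{N+2}$-modules, so tensoring with it preserves quasi-isomorphisms.
\end{proof}

\subsection{Projectors and finite approximation}
Choose a graded resolution of the bimodule $A_N$ by finitely generated projective bimodules. It is realized by a complex $P$ of split tangles, with a chain map $P\to1_N$, and is unique up to homotopy equivalence. This is Rozansky's projector \cite{Roz}. Reversing all cobordisms gives a complex $P^\vee$ of split tangles in non-negative degrees, with a chain map $1_N\to P^\vee$. On bimodules, this reversal is duality over $R$. Hence $A_N\to M(P^\vee)$ is also a quasi-isomorphism, and for $h=0$ it is an injective resolution.

A \emph{box} in an oriented link diagram is a rectangle crossed by a balanced set of parallel strands. The next lemma is a version, for our ground ring, of the finite approximation in \cite{Roz,Willis,MMSW}.

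\begin{lemma}\label{lem:approx}
Let $D$ be a link diagram with disjoint boxes. Let $D(k)$ be obtained by inserting $k$ positive full twists in each box, and let $C$ be the complex obtained by inserting $P$ in each box. For $k\gg0$ there is a graded isomorphism $H^0(C)\cong\BN^0(D(k))$ that commutes with dots placed outside the boxes.
\end{lemma}

\begin{proof}
For $h=0$, the complex of $k$ full twists on a balanced set of strands is homotopy equivalent to a complex in non-positive degrees, whose terms in degrees $\geq1-2k$ are split. This is proved in \cite[Section 8]{Roz} and \cite[Section 2]{Willis}; see also \cite[Theorem 2.1]{MMSW}.

Over $R$, use delooping and Gaussian elimination to obtain a complex $C_k$ whose differential has no invertible components. Its reduction modulo $h$ is minimal, and is therefore a summand of any homotopy equivalent complex. Thus $C_k$ also lies in non-positive degrees, with split terms in degrees $\geq1-2k$.

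A full twist on $N$ strands is related by Reidemeister moves to a curl of the whole set of strands. The curl can be removed by moving $N$ arcs across one hole. Since $(\theta^\pm)^N=1$, Lemma~\ref{lem:sweep} shows that $M(C_k)$ is quasi-isomorphic to $A_N$. So the part of $C_k$ in degrees $\geq1-2k$ can be continued to a projective resolution, which we may take as $P$. If $D$ has $n_+$ positive crossings, the two complexes in the statement then agree in degrees $\geq n_++1-2k$.
\end{proof}

\section{Hochschild classes from the Batson--Seed deformation}\label{sec:g}

\subsection{Two deformations of a cube}\label{sec:cube}
Fix $N=2n>0$ and write $A=A_N$. Consider the diagram on $S^2$ with holes at the two poles, $N$ meridians joining them, and the equator $\ell$. The north hole carries the left action, and the south hole the right action. Put a basepoint on $\ell$, in the gap between meridians that contains the marked points of both holes. Number the crossings $1,\dots,N$ starting from the basepoint. Let $x_i$ be the dot on the segment of $\ell$ that follows the $i$th crossing, and let $u=x_0=x_N$.

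For $\epsilon\in\{0,1\}^N$, let $F_\epsilon$ be the module of the corresponding resolution, with the convention for $\ell$ passing over the meridians. Set $F^k=\bigoplus_{|\epsilon|=k}F_\epsilon$ and $F=\bigoplus F^k$. These are modules over $A^e\otimes V$, and they are free over $V$.

Let $d_i$ and $\xi_i$ be the saddles that raise and lower $\epsilon_i$, multiplied by $(-1)^{\epsilon_1+\dots+\epsilon_{i-1}}$. Operators at different crossings anticommute, and neck-cutting gives $d_i\xi_i+\xi_id_i=x_{i-1}+x_i-h$. Put $d=\sum d_i$ and $\xi=\sum(-1)^i\xi_i$. Since $N$ is even, the alternating sum telescopes, and
\[
d^2=\xi^2=d\xi+\xi d=0.
\]
Up to rescaling summands by signs, $(F,d)$ and $(F,\xi)$ are the complexes for $\ell$ passing over and under the meridians. By Lemma~\ref{lem:sweep} at the north hole, their homologies $B^+$ and $B^-$ are concentrated in $F^n$, and
\begin{equation}\label{eq:B}
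B^\pm\cong{}_{\theta^\pm}A\otimes V.
\end{equation}
The subscript means that the left action is twisted.

Let $y$ be a variable of homological degree two. The Batson--Seed deformations \cite{BS} of the two complexes are
\begin{align*}
E^+&=(F\otimes\F[y],\ d+y\xi),\quad\text{with $F^k$ in degree $k-n$},\\
E^-&=(F\otimes\F[y],\ \xi+yd),\quad\text{with $F^k$ in degree $n-k$}.
\end{align*}
Multiplication by $y^k$ on $F^k$ is a chain map $\psi\colon E^+\to E^-[2n]$. Multiplication by $y^{N-k}$ on $F^k$ is a chain map $\psi'\colon E^-\to E^+[2n]$. Both composites equal $y^{2n}$.

The complexes $E^\pm$ are bounded below, and $E^\pm/y$ has homology only in degree zero. The long exact sequence for multiplication by $y$ therefore gives $H^*(E^\pm)=B^\pm\otimes\F[y]$. As there is no homology in negative degrees, there is a unique morphism $\eta^\pm\colon B^\pm\to E^\pm$ in the derived category of $A^e\otimes V$-modules that induces the identity on $H^0$. The morphisms $y^j\eta^\pm$ identify $E^\pm$ with $\bigoplus_{j\geq0}B^\pm[-2j]$. Hence
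\begin{equation}\label{eq:psi}
\psi\eta^+=\sum_{j=0}^ny^{n-j}\eta^-\psi_j
\end{equation}
for unique classes $\psi_j\in\Ext^{2j}_{A^e\otimes V}(B^+,B^-)$.

\begin{lemma}\label{lem:psi}
\begin{enumerate}[label=(\alph*)]
\item The map $\psi_0$ is an isomorphism.
\item The class $\psi_n$ is represented by the projection $(F,d)\to F^0[n]$, followed by the inclusion $F^0[n]\to(F,\xi)[2n]$.
\item The automorphisms $\theta^+$ and $\theta^-$ differ by conjugation by a unit of degree zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Expand $\psi'$ as in \eqref{eq:psi}. Comparing the coefficients of $y^{2n}$ in $\psi'\psi=\psi\psi'=y^{2n}$ shows that $\psi'_0$ is inverse to $\psi_0$. Part (b) is obtained by setting $y=0$ in \eqref{eq:psi}. By (a) and \eqref{eq:B}, reduction modulo $u$ gives a bimodule isomorphism ${}_{\theta^+}A\cong{}_{\theta^-}A$. Thus $\theta^+$ and $\theta^-$ differ by conjugation by a unit. The degree zero part of this unit is again a unit, and has the same property.
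\end{proof}

\subsection{The class $g_N$}
For the rest of Section~\ref{sec:g} we set $h=0$, so that $V=\F[u]/(u^2)$. By \eqref{eq:B}, the right action of Hochschild classes gives an isomorphism
\begin{equation}\label{eq:faithful}
\HH^*(A)\otimes V\xrightarrow{\ \cong\ }\Ext^*_{A^e\otimes V}(B^+,B^+).
\end{equation}

\begin{definition}
Let $a_j+b_ju\in\HH^{2j}(A)\otimes V$ be the class that corresponds to $\psi_0^{-1}\psi_j$, and let $g_N=1+\sum_{j=1}^n(a_j+b_ju)z^j$. We set $g_0=1$, and call the $a_j$ and $b_j$ the \emph{coefficients} of $g_N$.
\end{definition}

Identities involving these classes are power series identities in $z$, to be read coefficient by coefficient in $z$ and $u$.

\begin{proof}[Proof of Theorem~\ref{thm:g}(i)]
Take $N+N'$ meridians, and divide both holes. For the remaining fillings, there is a circle in $S^2$ that meets the diagram only at the basepoint and at the segment of $\ell$ after crossing $N$. Every resolution is a connected sum along this circle, so
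\[
eF_{(N+N')}e=F_{(N)}\otimes_VF_{(N')},
\]
where the subscripts record the number of meridians. Because $N$ is even, $d$ and $\xi$ are the tensor product differentials, up to rescaling summands by signs. Such a rescaling does not affect $\psi$. Therefore $eE^\pm e$ is the tensor product over $V[y]$ of the complexes for $N$ and $N'$, and $\psi=\psi\otimes\psi$.

The terms and homologies of these complexes are free over $V$. The K\"unneth formula gives $eB^\pm e=B^\pm_{(N)}\otimes_VB^\pm_{(N')}$, and uniqueness gives $\eta^\pm=\eta^\pm\otimes\eta^\pm$. By \eqref{eq:psi}, the class $\psi_j$ restricts to $\sum_k\psi_k\otimes\psi_{j-k}$. Thus $\res(g_{N+N'})$ and $g_N\otimes g_{N'}$ have the same right action on $eB^+e$. This action is faithful, as in \eqref{eq:faithful}.
\end{proof}

For a hole $\alpha$, we write $g_\alpha$ for the action of the appropriate $g_N$ through the left module structure at $\alpha$.

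\begin{corollary}\label{cor:conserve}
Let $T$ be a flat tangle in a rectangle, with holes $\alpha$ and $\beta$. Then $g_\alpha g_\beta=1$ on $M(T)$. Moreover $\iota(g_N)=g_N^{-1}$. Consequently, when $M(T)$ is viewed as a bimodule, the left and right actions of $g$ on it agree.
\end{corollary}

\begin{proof}
Join the two holes by a band along one side of the rectangle. We get a flat diagram $T_0$ with one hole, and $M(T)=eM(T_0)$. Since $M(T_0)$ is projective, classes of positive degree act on it by zero. Theorem~\ref{thm:g}(i) now gives $g_\alpha g_\beta=1$.

In the bimodule notation, $g_\beta$ is the right action of $\iota(g)$. On $M(1_N)=A$, the left and right actions of $\HH^{\mathrm{ev}}(A)$ coincide and are faithful. Hence $g_N\,\iota(g_N)=1$. The last claim follows from the first two.
\end{proof}

\subsection{Detecting perfect complexes}

\begin{proof}[Proof of Theorem~\ref{thm:g}(ii)]
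If $M$ is perfect, then $\Hom(M,M[k])=0$ for $k\gg0$, so the coefficients are nilpotent on $M$. We prove the converse by induction on $N$. The case $N=0$ is trivial. Suppose that all the coefficients are nilpotent on $M$.

For $i\in\Z/N$, let $\cap_i$ be the $(A_{N-2},A_N)$-bimodule of the flat diagram that caps off the points $i$ and $i+1$. We claim that $\cap_i\otimes_AM$ is perfect. For $1\leq i<N$, the diagram lies in a rectangle. By Corollary~\ref{cor:conserve}, the coefficients of $g_{N-2}$ are nilpotent on $\cap_i\otimes_AM$, and the inductive hypothesis applies.

For $i=N$, move the cap across the hole with $N-2$ endpoints. By Lemma~\ref{lem:sweep}, this changes $\cap_N$, up to a twist of the left action and a shift, into the complex of a tangle in a rectangle. Each resolution of that tangle factors through some $\cap_i$ with $i<N$. Tensoring with the bimodule of a flat tangle preserves perfect complexes, so the claim follows.

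Now consider the resolutions $F_\epsilon$. If $\epsilon$ is not constant, then the cyclic sequence $\epsilon$ contains both a change from $0$ to $1$ and a change from $1$ to $0$. One of these produces an arc joining two cyclically adjacent points of the south hole. So $F_\epsilon$ factors through some $\cap_i$, and $F_\epsilon\otimes_AM$ is perfect.

If $\epsilon$ is constant, the resolution joins the two holes by a rotation through one step. Thus $F^0$ and $F^N$ are copies of $A$ twisted by automorphisms. On each of them, $u$ acts as left multiplication by a central element of $A$, namely a dot at one endpoint.

We pass to the quotient of $D^b(A)$ by the perfect complexes. As $A$ is self-injective, this is the stable module category \cite{Buch}, which has the Krull--Schmidt property. Set $M'={}_{\theta^+}A\otimes_AM$ and
\[
W=B^+\otimes_AM=M'\oplus uM'.
\]
Let $\mathrm{in}\colon M'\to W$ be the inclusion of the first summand, and $\mathrm{pr}\colon W\to M'$ the projection to the second. Identify $B^-$ with $B^+$ using $\psi_0$. In the stable category, the complexes $(F,d)\otimes_AM$ and $(F,\xi)\otimes_AM$ give exact triangles
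\begin{align*}
(F^N\otimes_AM)[-n]&\xrightarrow{\ i\ }W\xrightarrow{\ p\ }(F^0\otimes_AM)[n]\longrightarrow,\\
(F^0\otimes_AM)[-n]&\xrightarrow{\ i'\ }W\xrightarrow{\ p'\ }(F^N\otimes_AM)[n]\longrightarrow.
\end{align*}

Let $x\in A$ be the central element by which $u$ acts on $F^0$, and let $\kappa=(u-x)\circ\mathrm{in}$. Then $\mathrm{pr}\circ\kappa$ is the identity, and $W$ is the direct sum of the images of $\mathrm{in}$ and $\kappa$. Since $p\circ\kappa=0$, we can write $\kappa=i\circ w$, and $w$ is a split monomorphism. The source and target of $w$ are images of $M$ under autoequivalences, so they have the same number of indecomposable summands. Hence $w$ is an isomorphism. It follows that the first triangle splits, and that $p\circ\mathrm{in}$ and $\mathrm{pr}\circ i$ are isomorphisms. The same argument for the second triangle shows that $\mathrm{pr}\circ i'$ is an isomorphism.

By Lemma~\ref{lem:psi}(b), the class $a_n+b_nu$ acts on $W$ as $i'[2n]\circ p$. Therefore the action of $b_n$ on $M$, twisted by $\theta^+$, equals $(\mathrm{pr}\circ i')[2n]\circ(p\circ\mathrm{in})$. So $b_n$ is both invertible and nilpotent on $M$ in the stable category. We conclude that $M$ is zero there, which means that it is perfect.
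\end{proof}

\subsection{Koszul objects and Tate homology}

\begin{lemma}\label{lem:koszul}
Any morphism in $D^b(A^e)$ from a perfect complex $Q$ to $A$ factors through a perfect complex $\K$ with the following properties. It is obtained from $A$ by successively taking fibers of powers of the coefficients of $g_N$, acting on the left, and all these coefficients are nilpotent on it.
\end{lemma}

\begin{proof}
List the coefficients as $c_1,\dots,c_l$. Start with $\K_0=A$, and let $\K_i$ be the fiber of $c_i^{k_i}$ acting on $\K_{i-1}$. We have $\Hom(Q,\K_{i-1}[k])=0$ for $k\gg0$. So if $k_i$ is large, the morphism $Q\to\K_{i-1}$ lifts to $\K_i$. The class $c_i^{2k_i}$ is zero on $\K_i$, and nilpotence is inherited by the later fibers. Put $\K=\K_l$.

For each simple left module $G$, the coefficients are nilpotent on $\K\otimes^L_AG$. This complex is perfect by Theorem~\ref{thm:g}(ii). Thus $G'\otimes^L_A\K\otimes_A^LG$ has bounded homology for all simple $G$ and $G'$. These homologies count the terms in the minimal projective resolution of the bimodule $\K$, which is therefore bounded.
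\end{proof}

Let $\bA=\bigotimes_\sigma A_{N_\sigma}$ be a finite tensor product of arc algebras. Let $\bP$ and $\bP^\vee$ be the tensor products of the corresponding complexes $P$ and $P^\vee$, which we identify with their complexes of bimodules. Let $\hP$ be the cone of the composite $\bP\to\bA\to\bP^\vee$. For bounded complexes $Y$ and $Y'$ of finitely generated right and left $\bA$-modules, the Tate homology is
\[
\hT(Y,Y')=H^*(Y\otimes_\bA\hP\otimes_\bA Y').
\]
The terms of $\hP$ are projective bimodules, so $\hT$ is a cohomological functor on the bounded derived category in each variable. It vanishes when $Y'$ is perfect, because $\hP$ is contractible as a complex of left modules.

The two actions of $\HH^{\mathrm{ev}}(\bA)$ on $\hT(Y,Y')$, through $Y$ and through $Y'$, agree. Indeed, let $W$ be a bounded complex of bimodules that are projective on each side. Both $W\otimes_\bA\hP$ and $\hP\otimes_\bA W$ are complete resolutions of $W$, so they are naturally homotopy equivalent \cite{Buch}. This gives an isomorphism $\hT(Y\otimes_\bA W,Y')\cong\hT(Y,W\otimes_\bA Y')$ that is natural in $W$, and every Hochschild class is represented by a map between such complexes.

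\begin{lemma}\label{lem:tate}
If the coefficients of all the classes $g_{N_\sigma}$ act nilpotently on $\hT(Y,Y')$, then $\hT(Y,Y')=0$.
\end{lemma}

\begin{proof}
Take a complex $\K$ as in Lemma~\ref{lem:koszul} for each factor of $\bA$, and tensor these with $Y'$ one fiber at a time. We obtain complexes $Y'=Y'_0,Y'_1,\dots,Y'_l$. Each $Y_i'$ is the fiber of a power $c_i$ of a coefficient, acting on $Y'_{i-1}$, and $Y'_l$ is perfect. By the long exact sequences, all coefficients are nilpotent on each $\hT(Y,Y_i')$. If $\hT(Y,Y'_i)=0$, then $c_i$ is both invertible and nilpotent on $\hT(Y,Y'_{i-1})$, so that group vanishes too. Since $\hT(Y,Y'_l)=0$, the lemma follows by descending induction.
\end{proof}

\section{The $s$-invariant of cables in $\SSr$}\label{sec:cables}

\subsection{Inserting projectors}\label{sec:setup}
We return to the ground ring $R$. Let $L=L_0\cup J(\vec n)$ be as in Theorem~\ref{thm:cable}. We discard the components $J_i$ with $n_i=0$.

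Present $\SSr$ by a dotted unlink. Draw a diagram $D$ of $L$ in which the strands through the $j$th dotted circle run vertically through a box, called the $j$th \emph{handle box}. After an isotopy, we may assume that $L_0$ is drawn in a disk away from the handle boxes, and that $J(\vec n)$ is the blackboard cable of a diagram of $J$. The parallel strands that replace one strand of $J$ form a \emph{bunch}. Every $J_i$ passes through some handle box, since $[J_i]\neq0$. Let $D(k)$ be the link in $S^3$ obtained by inserting $k$ positive full twists in each handle box. If $\operatorname{char}\F\neq2$, then $s(L)=s(D(k))$ for $k\gg0$ by \cite[Theorem 1.4]{MMSW}.

Each time a bunch passes through a handle box, put two small boxes on it, one just above the handle box and one just below. We call these small boxes \emph{sites}. Let $\bA$ be the tensor product of their arc algebras, and define $\bP$, $\bP^\vee$ and $\hP$ as before, now over $R$.

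Let $C(Q)$ be the complex obtained by inserting $P$ in each handle box and $Q$ in the sites. We always form total complexes using direct sums. Writing $C(1)$ for the case of identity tangles in the sites, we have graded chain maps
\begin{equation}\label{eq:maps}
C(\bP)\longrightarrow C(1)\longrightarrow C(\bP^\vee).
\end{equation}
They commute with dots outside the boxes, and the cone of their composite is $C(\hP)$. By Lemma~\ref{lem:approx},
\begin{equation}\label{eq:C1}
H^0C(1)\cong\BN^0(D(k))\qquad\text{for }k\gg0.
\end{equation}

Split tangles in the sites cut the diagram into pieces. There is one piece for each handle box. The rest is a holed diagram $D'$, with one hole for each site. It consists of $L_0$ and of bunches that join the holes in pairs. Thus, for $Q=\bP$, $\bP^\vee$ or $\hP$,
\begin{equation}\label{eq:network}
C(Q)=Y\otimes_\bA Q\otimes_\bA Y',\qquad Y=\bigotimes_{j=1}^reM(P)e,\qquad Y'=M(D').
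\end{equation}
In the $j$th factor of $Y$, the idempotent $e$ divides the strands of the $j$th handle box into its bunches.

We put the basepoints of the components of $J(\vec n)$ at endpoints of holes, and those of $L_0$ away from the bunches.

\begin{lemma}\label{lem:untangle}
In the derived category of graded $\bA$-modules, $Y'$ is isomorphic to the tensor product of the complex of $L_0$ with one identity bimodule for each bunch of $D'$. The isomorphism commutes with the dots at the basepoints.
\end{lemma}

\begin{proof}
Take the bunches one at a time. Retract the hole at one end of the bunch along it, until the bunch has no crossings. Each step is a move as in Lemma~\ref{lem:sweep}. Passing another bunch, or another part of the same bunch, takes an even number of steps. The number of crossings with $L_0$ is also even, because both ends of the bunch lie outside the disk containing $L_0$. So the total twist at the hole is a word of even length in $\theta^+$ and $\theta^-$. By Lemma~\ref{lem:psi}(c), it is conjugation by a unit of degree zero, and does not change the isomorphism class of the complex. At the end we have the split union of $L_0$ and identity tangles.
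\end{proof}

\begin{lemma}\label{lem:value}
In $H^0C(\bP)/(h-1)$, the joint eigenspace of the dots, with the eigenvalues given by the orientation of $L$, is a line. Its filtration level is $s(L_0)-2\sum n_i-1$.
\end{lemma}

\begin{proof}
The complex $\bP$ is bounded above and consists of projective bimodules. So in \eqref{eq:network} we may replace $Y$ and $Y'$ by quasi-isomorphic bounded above complexes that are free over $R$. Replace each $eM(P)e$ by $eA_Ne$, which is a tensor product of identity bimodules, one for each bunch. Replace $Y'$ as in Lemma~\ref{lem:untangle}.

The result is the complex of the split union of $L_0$ with $m$ round, crossingless bunches, each containing some copies of $P$. The checkerboard colors at the basepoints are unchanged, since each bunch has an even number of strands. By Lemma~\ref{lem:approx}, the homology in degree zero, together with its dots, is that of
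\[
L_0\sqcup T^{k_1}_{n_1,n_1}\sqcup\dots\sqcup T^{k_m}_{n_m,n_m}
\]
for some $k_i\geq1$. By \eqref{eq:split} and \eqref{eq:torus}, this link has $s$-invariant $s(L_0)-2\sum n_i$.
\end{proof}

\subsection{Vanishing of Tate homology}
The homological hypothesis on $J$ is used in the following step.

\begin{proposition}\label{prop:vanish}
The complex $C(\hP)/h$ is acyclic.
\end{proposition}

\begin{proof}
Set $h=0$. Any cycle lies in the subcomplex obtained by replacing $P$, in each handle box, by a bounded truncation $P^{\geq-k}$. By Lemma~\ref{lem:koszul}, the inclusion $P^{\geq-k}\to P$ factors up to homotopy through a bounded complex $\K_j$ of projective bimodules, of the kind described there. Let $Y_\K=\bigotimes_je\K_je$. It suffices to show that $\hT(Y_\K,Y')=0$.

Let $\Lambda$ be the tensor product, over the sites, of the rings $\HH^{\mathrm{ev}}(A_{N_\sigma})$. Let $\mathfrak a\subset\Lambda$ be the ideal of elements that act nilpotently on $\hT(Y_\K,Y')$. It contains any element that is nilpotent on $Y_\K$ or on $Y'$. Let $g_\sigma$ be the image of $g_{N_\sigma}$ in the abelian group
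\[
\Gamma=1+z\bigl((\Lambda/\mathfrak a)\otimes V\bigr)[[z]].
\]
The class $g_{N_\sigma}$ acts on $Y'$ as $g_\alpha$, and on $Y_\K$ as $g_\beta^{-1}$, where $\alpha$ and $\beta$ are the two holes at $\sigma$; see Corollary~\ref{cor:conserve}. We claim that the following relations hold in $\Gamma$.
\begin{enumerate}
\item If $\sigma$ and $\sigma'$ are the two ends of a bunch of $D'$, then $g_\sigma g_{\sigma'}=1$.
\item If $\sigma$ and $\sigma'$ are joined by a bunch through a handle box, then $g_\sigma g_{\sigma'}=1$.
\item For each handle box, the product of the $g_\sigma$ over the sites just above it is $1$.
\end{enumerate}
Relation (1) holds on $Y'$, by Lemma~\ref{lem:untangle} and Corollary~\ref{cor:conserve}. Relation (2) holds on $eA_Ne$, by the same corollary. Since $e\K_je$ is built from finitely many shifts of $eA_Ne$ by taking fibers, (2) holds on it up to nilpotents. For (3), recall that the coefficients of $g_N$ are nilpotent on $\K_j$. By Theorem~\ref{thm:g}(i), the left action of $g_N$ induces on $e\K_je$ the product of the actions at the upper holes. This proves the claim.

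Orient $J$. Along $J_i$, the sites alternate between those where $J_i$ enters a handle box and those where it leaves one. By (1) and (2), there is an element $\gamma_i\in\Gamma$ such that $g_\sigma=\gamma_i$ at the leaving sites and $g_\sigma=\gamma_i^{-1}$ at the entering sites. Let $m_{ji}$ be the algebraic number of times $J_i$ runs upward through the $j$th handle box. Then (3) reads
\[
\prod_{i=1}^m\gamma_i^{m_{ji}}=1,\qquad j=1,\dots,r.
\]

Suppose that some $\gamma_i\neq1$. Let $z^k$ be the lowest positive power of $z$ that appears in any $\gamma_i$, and let $c_i$ be its coefficient in $\gamma_i$. Then $\sum_im_{ji}c_i=0$ for all $j$. The $c_i$ lie in a vector space over $\F$, and by hypothesis the columns of $(m_{ji})$ are linearly independent over $\F$. So all $c_i=0$, a contradiction.

Thus every $g_\sigma$ equals $1$, which means that all the coefficients lie in $\mathfrak a$. Lemma~\ref{lem:tate} gives $\hT(Y_\K,Y')=0$.
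\end{proof}

\subsection{Computation of the invariant}

\begin{restated}{thm:cable}
With $J$ and $L_0$ as above, $s(L_0\cup J(\vec n))=s(L_0)-2\sum n_i$. More precisely, this is the value of $s(D(k))$ for all large $k$, over any field.
\end{restated}

\begin{proof}
Let $f\colon H^0C(\bP)\to H^0C(1)$ and $f'\colon H^0C(1)\to H^0C(\bP^\vee)$ be induced by \eqref{eq:maps}. The source and target of $f$ are finitely generated graded $R$-modules. We have an exact sequence
\[
H^{-1}C(\hP)\longrightarrow H^0C(\bP)\xrightarrow{\ f'f\ }H^0C(\bP^\vee)\longrightarrow H^0C(\hP).
\]
The complex $C(\hP)$ is free over $R$, so Proposition~\ref{prop:vanish} shows that $h$ acts bijectively on its homology. Hence the kernel of $f'f$ is $h$-divisible. It is also finitely generated and graded, so it is zero. Moreover, the cokernel of $f'f$ has no $h$-torsion.

It follows that $\operatorname{im}(f')/\operatorname{im}(f'f)$ is a finitely generated graded module without $h$-torsion, and is therefore free. So the injection $f'f\colon H^0C(\bP)\to\operatorname{im}(f')$ has a graded left inverse, and then so does $f$.

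After setting $h=1$, the map $f$ is thus injective and preserves the filtration level of every element. It commutes with the dots. By \eqref{eq:C1}, it must carry the line of Lemma~\ref{lem:value} onto the Lee line of $D(k)$. Therefore $s(D(k))-1=s(L_0)-2\sum n_i-1$.
\end{proof}

\section{Adjunction in doubles}\label{sec:adj}

\subsection{The adjunction inequality}

\begin{restated}{thm:main}
Let $Z$ be a $2$-handlebody with $H_2(Z;\F)=0$, and let $X=DZ\,\#\,(\#^t\bCP)$. If $\Sigma\subset X\setminus(B^4\sqcup B^4)$ is an oriented cobordism from $L_1$ to $L_2$, each of whose components meets $L_2$, then
\[
s(L_2)\leq s(L_1)-\chi(\Sigma)-[\Sigma]^2-|[\Sigma]|.
\]
\end{restated}

\begin{proof}
We may assume that $Z$ has one $0$-handle. Let $Z_1=\natural^r(S^1\times B^3)$ be the union of its $0$- and $1$-handles, and let $J\subset\partial Z_1$ be the framed attaching link of its $2$-handles. The condition $H_2(Z;\F)=0$ says exactly that the components of $J$ are linearly independent in $H_1(\partial Z_1;\F)$.

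After reversing orientations, $\Sigma$ becomes a cobordism from $L_2$ to $L_1$ in the twice-punctured $\overline X\cong DZ\,\#\,(\#^t\CP)$. The manifold $\overline X$ is obtained from $Z_1$ by attaching $2$-handles along
\begin{itemize}
\item the link $J$,
\item a $0$-framed meridian of each $J_i$,
\item $t$ split unknots with framing $+1$,
\end{itemize}
and then $3$-handles and a $4$-handle; see \cite[Example 4.6.3]{GS}. We take the two punctures to lie in the $0$-handle.

By general position, we can isotope $\Sigma$ off the $3$- and $4$-handles, and arrange that it meets the $2$-handles in parallel copies of their cores. Deleting these disks leaves a surface $\Sigma_0$ in the twice-punctured $Z_1$. Its boundary on $\partial Z_1$ is a cable $L$ of the attaching link, and $\chi(\Sigma_0)=\chi(\Sigma)-|L|$. Every component of $\Sigma_0$ still meets $L_2$.

The link $L$ is null-homologous, and so are the meridians and the unknots. Since the $[J_i]$ are independent, the cable of each $J_i$ is balanced. Thus $L=L_0\cup J(\vec n)$, where $L_0$ consists of the cables of the meridians and of the unknots. The link $L_0$ lies in a ball. As a link in $S^3$, it is the split union of an unlink and the torus links $T^1_{p_j,q_j}$, where $|p_j-q_j|=|d_j|$. By \eqref{eq:torus},
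\[
s(T^1_{p_j,q_j})-1+p_j+q_j=d_j^2-|d_j|.
\]
Choose a diagram $D$ for $L$ as in Section~\ref{sec:setup}. Theorem~\ref{thm:cable} and \eqref{eq:split} give, for large $k$,
\begin{equation}\label{eq:total}
s(D(k))+|L|=s(L_0)+|L_0|=1+\sum_j(d_j^2-|d_j|)=1-[\Sigma]^2-|[\Sigma]|.
\end{equation}

Now cancel the $1$-handles of $Z_1$ by attaching $2$-handles along meridians of the dotted circles, away from $L$. This turns $Z_1$ into $B^4$. Changing the framing of one of these $2$-handles by one adds a full twist to the strands through the dotted circle. So we can choose the framings to make $L$ become $D(k)\subset\partial B^4$. Join the puncture carrying $L_1$ to $\partial B^4$ by an arc disjoint from $\Sigma_0$, and remove a neighborhood of the arc. Then $\Sigma_0$ is a cobordism in $I\times S^3$ from $L_2$ to $L_1\sqcup D(k)$. By \eqref{eq:cob} and \eqref{eq:split},
\[
s(L_2)\leq s(L_1)+s(D(k))-1-\chi(\Sigma)+|L|.
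\]
Substituting \eqref{eq:total} completes the proof.
\end{proof}

\begin{remark}
Some homological hypothesis on $Z$ is needed. The manifold $\CP\#\bCP$ is the double of a disk bundle over $S^2$. In it the right-handed trefoil, which has $s=2$, bounds a null-homologous disk.
\end{remark}

\subsection{Applications}

\begin{proof}[Proof of Corollary~\ref{cor:spheres}]
Call a closed oriented four-manifold \emph{good} if it is a connected summand of a manifold as in Theorem~\ref{thm:main}. The manifolds in (b) are good. Let $X$ be as in (a). After turning the handle decomposition upside down if necessary, $Z=X\setminus B^4$ is an $\F$-acyclic $2$-handlebody. Since $DZ=X\#\overline X$, the manifold $X$ is good.

Connected sums of good manifolds are good, because $DZ\#DZ'=D(Z\natural Z')$. If $X'$ is a Gluck twist of $X$, then $X'\#\bCP\cong X\#\bCP$ by \cite{AY}, so Gluck twists preserve goodness as well. The class of manifolds in the statement is closed under orientation reversal. Thus, for each $X$ in it, both $X$ and $\overline X$ are good.

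Such an $X$ has $b_2(X)=0$. A cobordism in the twice-punctured $X$ therefore gives a cobordism as in Theorem~\ref{thm:main} with all $d_j=0$. Taking $L_1=\varnothing$ proves the first claim. Applying the theorem to a concordance, and to its reverse in $\overline X$, proves the second. A link that bounds disjoint disks is concordant to the unlink, which proves the third.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zero}]
The exterior $E\subset B^4$ of a system of ribbon disks for $L$ is a $2$-handlebody \cite[Section 6.2]{GS}. Its boundary is the zero-surgery on $L$. We have $H_2(E)=0$, and $H_1(\partial E)\to H_1(E)\cong\Z^m$ is an isomorphism.

Reversing the orientation of $E$ if necessary, identify $\partial E$ with the zero-surgery on $L'$. Attach $0$-framed $2$-handles to $E$ along the meridians of $L'$. The result is a $2$-handlebody $W$ with boundary $S^3$, and the cocores of the new handles are disjoint disks bounded by $L'$. The $m$ meridians generate $H_1(\partial E)\cong\Z^m$, so $W$ is an integral homology ball. Apply Corollary~\ref{cor:spheres}(a) to $W\cup B^4$, for $L'$ and for each of its components.
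\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rational}]
By \cite[Theorem 1.1 and the remark following it]{Levine}, the manifold $X_0$ is the double of a disk bundle over $\mathbb{RP}^2$, and every strongly negative amphichiral knot $K$ is slice in $X_0$. The disk bundle is a $2$-handlebody, and is $\F$-acyclic because $\operatorname{char}\F\neq2$. So the first claim follows from Corollary~\ref{cor:spheres}(b).

A slice disk for $K$ gives a concordance from $U$ to $K$ in the twice-punctured $X_0$. It matches the Seifert framings, since $b_2(X_0)=0$. Inserting the pattern along it gives a concordance from $Q(U)$ to $Q(K)$, and Corollary~\ref{cor:spheres} applies again.
\end{proof}

\section{Open problems}\label{sec:open}

\subsection{General negative definite four-manifolds}
The statement one would like is the inequality of Theorem~\ref{thm:main} for every closed four-manifold with $b_2^+=0$. We have neither a proof nor a counterexample, and the following two cases remain open.

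\begin{question}
Does Corollary~\ref{cor:spheres} hold for all homotopy $4$-spheres? Does the adjunction inequality hold for all geometrically simply connected, negative definite four-manifolds with $b_2>0$?
\end{question}

In both cases the attaching circles of the $2$-handles can be homologically dependent, and then the proof of Proposition~\ref{prop:vanish} breaks down. Theorem~\ref{thm:cable} is false for dependent links. For example, if $J\subset S^3$ is the $(-1)$-framed unknot, then $J(1)$ is the positive Hopf link, with $s=1$ instead of $-1$. An extension would have to use that the $2$-handles can be followed by $3$- and $4$-handles to give a closed negative definite manifold.

\subsection{Torsion}
Over a field of characteristic $p$, our proof requires the attaching circles to be independent modulo $p$.

\begin{question}
Does Theorem~\ref{thm:main} hold over every field as soon as $H_2(Z;\Q)=0$? In particular, does Corollary~\ref{cor:rational} hold in characteristic two?
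\end{question}

\begin{thebibliography}{MMSW23}

\bibitem[AP26]{AP} A.~Akhmedov and B.~D. Park, \emph{Homotopy four-spheres, projective planes, and circle surgery}, arXiv:2612.08655.

\bibitem[AY13]{AY} S.~Akbulut and K.~Yasui, \emph{Gluck twisting $4$-manifolds with odd intersection form}, Math. Res. Lett. \textbf{20} (2013).

\bibitem[BN05]{BN} D.~Bar-Natan, \emph{Khovanov's homology for tangles and cobordisms}, Geom. Topol. \textbf{9} (2005).

\bibitem[BS15]{BS} J.~Batson and C.~Seed, \emph{A link-splitting spectral sequence in Khovanov homology}, Duke Math. J. \textbf{164} (2015).

\bibitem[BW08]{BW} A.~Beliakova and S.~Wehrli, \emph{Categorification of the colored Jones polynomial and Rasmussen invariant of links}, Canad. J. Math. \textbf{60} (2008).

\bibitem[BIK08]{BIK} D.~Benson, S.~B. Iyengar and H.~Krause, \emph{Local cohomology and support for triangulated categories}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008).

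\bibitem[Bro26]{Brod} E.~Brod, \emph{Rationally slice knots that are not biprojectively H-slice}, arXiv:2610.41996.

\bibitem[Buc21]{Buch} R.-O. Buchweitz, \emph{Maximal Cohen--Macaulay modules and Tate cohomology}, Math. Surveys Monogr. 262, Amer. Math. Soc., 2021.

\bibitem[DLVW22]{DLVW} A.~Daemi, T.~Lidman, D.~S. Vela-Vick and C.-M.~M. Wong, \emph{Ribbon homology cobordisms}, Adv. Math. \textbf{408} (2022).

\bibitem[DG25]{DG} N.~Dunfield and S.~Gong, \emph{Ribbon concordances and slice obstructions: experiments and examples}, preprint, 2025.

\bibitem[EHS$^+$04]{EHSST} K.~Erdmann, M.~Holloway, N.~Snashall, \O.~Solberg and R.~Taillefer, \emph{Support varieties for selfinjective algebras}, $K$-Theory \textbf{33} (2004).

\bibitem[FGMW10]{FGMW} M.~Freedman, R.~Gompf, S.~Morrison and K.~Walker, \emph{Man and machine thinking about the smooth $4$-dimensional Poincar\'e conjecture}, Quantum Topol. \textbf{1} (2010).

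\bibitem[GST10]{GST} R.~Gompf, M.~Scharlemann and A.~Thompson, \emph{Fibered knots and potential counterexamples to the Property 2R and Slice-Ribbon Conjectures}, Geom. Topol. \textbf{14} (2010).

\bibitem[GS99]{GS} R.~Gompf and A.~Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

\bibitem[GH22]{GH} E.~Gorsky and M.~Hogancamp, \emph{Hilbert schemes and $y$-ification of Khovanov--Rozansky homology}, Geom. Topol. \textbf{26} (2022).

\bibitem[Kho02]{Kh} M.~Khovanov, \emph{A functor-valued invariant of tangles}, Algebr. Geom. Topol. \textbf{2} (2002).

\bibitem[Lee05]{Lee} E.~S. Lee, \emph{An endomorphism of the Khovanov invariant}, Adv. Math. \textbf{197} (2005).

\bibitem[Lev22]{Levine} A.~S. Levine, \emph{A note on rationally slice knots}, arXiv:2212.12951.

\bibitem[MTV07]{MTV} M.~Mackaay, P.~Turner and P.~Vaz, \emph{A remark on Rasmussen's invariant of knots}, J. Knot Theory Ramifications \textbf{16} (2007).

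\bibitem[MMSW23]{MMSW} C.~Manolescu, M.~Marengon, S.~Sarkar and M.~Willis, \emph{A generalization of Rasmussen's invariant, with applications to surfaces in some four-manifolds}, Duke Math. J. \textbf{172} (2023); arXiv:1910.08195.

\bibitem[MP23]{MP} C.~Manolescu and L.~Piccirillo, \emph{From zero surgeries to candidates for exotic definite $4$-manifolds}, J. Lond. Math. Soc. \textbf{108} (2023).

\bibitem[Nak23]{Nak} K.~Nakamura, \emph{Trace embeddings from zero surgery homeomorphisms}, J. Topol. \textbf{16} (2023).

\bibitem[OS03]{OS} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Knot Floer homology and the four-ball genus}, Geom. Topol. \textbf{7} (2003).

\bibitem[Ras10]{Ras} J.~Rasmussen, \emph{Khovanov homology and the slice genus}, Invent. Math. \textbf{182} (2010).

\bibitem[Ren24]{Ren} Q.~Ren, \emph{Lee filtration structure of torus links}, Geom. Topol. \textbf{28} (2024); arXiv:2305.16089.

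\bibitem[RW24]{RW} Q.~Ren and M.~Willis, \emph{Khovanov homology and exotic $4$-manifolds}, arXiv:2402.10452.

\bibitem[Roz10]{Roz} L.~Rozansky, \emph{A categorification of the stable $SU(2)$ Witten--Reshetikhin--Turaev invariant of links in $S^2\times S^1$}, arXiv:1011.1958.

\bibitem[SZ24]{SZ} I.~Sullivan and M.~Zhang, \emph{Kirby belts, categorified projectors, and the skein lasagna module of $S^2\times S^2$}, preprint, 2024.

\bibitem[Wil21]{Willis} M.~Willis, \emph{Khovanov homology for links in $\#^r(S^2\times S^1)$}, Michigan Math. J. \textbf{70} (2021).

\bibitem[Zem19]{Zemke} I.~Zemke, \emph{Knot Floer homology obstructs ribbon concordance}, Ann. of Math. \textbf{190} (2019).

\end{thebibliography}

\end{document}
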